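\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}

\title{The isometric Ramsey problem for $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_p(N)$ be the largest $n$ such that every metric space on $N$ points has an $n$-point subspace that embeds isometrically into $\ell_p$. Bartal, Linial, Mendel, and Naor proved that $R_p(N)=3$ for $1<p<\infty$ and $N\geq 3$. They left the case $p=1$ open, with the bounds $4\leq R_1(N)\leq O(\log N)$. We show that $R_1(N)=(\log N)^{\Theta(1)}$.

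The main ingredient is a Ramsey theorem for subadditive functions on ordered sets. Among any $2^{n^{O(1)}}$ elements there are $n$ on which such a function is, up to an additive term, a non-negative combination of directed cuts.
\end{abstract}

\noindent\textbf{AMS Subject Classification.} 05D10, 46B85, 51F99

\noindent\textbf{Keywords.} Ramsey theory, metric spaces, isometric embeddings, cut cone

\section{Introduction}

For $p\in[1,\infty]$ and $\alpha\geq 1$, the \emph{metric Ramsey function} $R_p(\alpha,N)$ is the largest $n$ such that every $N$-point metric space has an $n$-point subspace that embeds into $\ell_p$ with distortion at most $\alpha$. Its study goes back to Bourgain, Figiel, and Milman \cite{BFM}, who sought a nonlinear form of Dvoretzky's theorem and proved that $R_2(\alpha,N)=\Omega_\alpha(\log N)$ for every $\alpha>1$. Bartal, Linial, Mendel, and Naor \cite{BLMN1,BLMN2} found a phase transition at $\alpha=2$: for $p\in[1,2]$, the function $R_p(\alpha,N)$ has order $\log N$ if $1<\alpha<2$, and is at least a power of $N$ if $\alpha>2$. See \cite{MN} for sharper bounds when $\alpha$ is large, and for algorithmic applications.

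These lower bounds are proved by finding a subspace close to an ultrametric. They say nothing when no distortion is allowed, and this is the case we consider. We write $R_p(N)=R_p(1,N)$.

\subsection{Isometric embeddings}

Every finite metric space embeds isometrically into $\ell_\infty$, so $R_\infty(N)=N$. At the other extreme, it is shown in \cite{BLMN2} that $R_p(N)=3$ for $1<p<\infty$ and $N\geq 3$. That proof relies on uniform convexity, and the determination of $R_1(N)$ was posed in the same paper as an open problem. The best published bounds we are aware of are
$$4\leq R_1(N)\leq O(\log N)\qquad (N\geq 4).$$
The lower bound is the classical fact that four-point metrics embed into $\ell_1$ (see \cite{DL}), and the upper bound follows from \cite[Theorem 3]{BLMN2}. Our main result is that the upper bound is correct up to the power of the logarithm.

\begin{theorem}\label{thm:main}
If $N$ is sufficiently large, then $R_1(N)\geq(\log N)^{1/42}$. Consequently,
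$$R_1(N)=(\log N)^{\Theta(1)}.$$
\end{theorem}

For a subset $T$ of a finite set $S$, let $d_T(a,b)=|\mathbf 1_T(a)-\mathbf 1_T(b)|$. A metric $d$ on $S$ embeds isometrically into $\ell_1$ exactly when $d=\sum_Tw_Td_T$ with all $w_T\geq0$ \cite{DL}. In that case $a\mapsto(w_T^{1/p}\mathbf 1_T(a))_T$ embeds $(S,d^{1/p})$ isometrically into $\ell_p$. This gives the following counterpart of the equality $R_p(N)=3$.

\begin{corollary}
If $N$ is sufficiently large, then every $N$-point metric space $(X,d)$ has a subset $S$ of size at least $(\log N)^{1/42}$ such that $(S,d^{1/p})$ embeds isometrically into $\ell_p$ for every $p\in[1,\infty)$. In particular, $(S,d)$ is of negative type.
\end{corollary}

\subsection{Subadditive functions}

The difficult case of Theorem \ref{thm:main} is that of a space whose points almost lie on a line. Embeddability then depends on the small defects in the triangle inequality, which may have many different orders of magnitude. We treat this as a problem about ordered sets.

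A \emph{pair} in a linearly ordered set is always written $(a,b)$ with $a<b$. For a function $g$ on pairs and $a<b<c$, put
$$\partial g(a,b,c)=g(a,b)+g(b,c)-g(a,c).$$
Call $g$ \emph{subadditive} if $g\geq0$ and $\partial g\geq 0$. The \emph{directed cut} $\delta_T$ takes the value $1$ on $(a,b)$ if $a\notin T$ and $b\in T$, and $0$ otherwise. The function $\partial\delta_T$ is the indicator of the triples $(a,b,c)$ in which $T$ separates $b$ from both $a$ and $c$.

\begin{definition}
Let $h$ be a subadditive function on an ordered set $V$. A set $S\subset V$ is \emph{decomposable} if the restriction of $\partial h$ to $S$ is a non-negative combination of the functions $\partial\delta_T$, $T\subset S$.
\end{definition}

\begin{theorem}\label{thm:ordered}
Let $n$ be a sufficiently large power of two. Every subadditive function on an ordered set of size at least $2^{n^{39}}$ has a decomposable set of size $n$.
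\end{theorem}

Ramsey's theorem was applied to isometric embeddings before by Petrov, Stolyarov, and Zatitskiy \cite{PSZ}, who showed that for fixed $c$ and large $N$, every $N$-point metric space embeds into $\ell_\infty^{N-c}$. In our setting the relevant inequalities involve four or more points, and making them homogeneous with the hypergraph Ramsey theorem would cost several exponentials. The proof of Theorem \ref{thm:ordered} colors only points and pairs.

\medskip
\noindent\textbf{Organization.} After fixing notation, we prove Theorem \ref{thm:ordered} in Section \ref{sect:ordered}. In Section \ref{sect:metric}, we reduce general metric spaces to almost collinear ones and deduce Theorem \ref{thm:main}. Section \ref{sect:remarks} lists some questions that remain.

\subsection{Preliminaries}

All sets are finite and logarithms are in base $2$. Throughout, $n=2^D$ is a sufficiently large power of two. The words increasing and decreasing are used in the weak sense. We write $A<B$ if every element of $A$ precedes every element of $B$.

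For a function $\varphi$ on an ordered set, let $\Delta\varphi(a,b)=\varphi(b)-\varphi(a)$. A function $g$ on pairs satisfies $\partial g=0$ if and only if $g=\Delta\varphi$ for some $\varphi$. Let $\cC(S)$ be the cone of non-negative combinations of directed cuts on $S$. Reversing the order of $S$ exchanges $\delta_T$ with $\delta_{S\setminus T}$, so it preserves $\cC(S)$.

We use two standard bounds on Ramsey numbers (see \cite{GRS}). First, every $q$-coloring of the pairs of $q^{qn}$ points has a monochromatic clique of size $n$. Second, every red-green-blue coloring of the pairs of $(2n+M)^{2n}$ points has a red or green clique of size $n$, or a blue clique of size $M$.

\section{Decomposable sets}\label{sect:ordered}

In this section, we prove Theorem \ref{thm:ordered}. Fix a subadditive function $h$ on $V$, and let $\tau=\partial h$. For $a<b<c<d$, we have
\begin{equation}\label{eq:cocycle}
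\tau(a,b,c)+\tau(a,c,d)=\tau(a,b,d)+\tau(b,c,d).
\end{equation}
A \emph{gauge} on $Z\subset V$ is a non-negative function $g$ on the pairs of $Z$ with $\partial g=\tau$. Thus $h$ is a gauge, and by (\ref{eq:cocycle}) so are $\tau(x,\cdot,\cdot)$ for $x<Z$ and $\tau(\cdot,\cdot,x)$ for $x>Z$. If some gauge on $S$ lies in $\cC(S)$, then $S$ is decomposable. We use the parameters
$$\varepsilon_k=(8n)^{-k},\qquad \Gamma=n^2/\varepsilon_D,\qquad \Lambda=16n^2\Gamma^2,\qquad \Omega=2n\Lambda^n.$$

Here is an outline of the argument. In each step we find a point $x$, a scale $\lambda$, and a dense graph $H$ such that the gauge $f$ belonging to $x$ is at most about $\lambda$ on $H$. The pairs on which $f$ is not much larger than $\lambda$ can be used to continue a certain sequence ending in $x$, called a chain, and chains are decomposable. The pairs on which $f$ is much larger than $\lambda$ are useful for a different reason: under suitable conditions, two sets made of such pairs and completely joined in $H$ can be glued together, which doubles the size. Only $O(\log n)$ rounds of doubling are needed, so we can afford to distinguish a constant number of cases in each round. Keeping track of all cases at once, we finish after $n^{O(1)}$ steps, each of which shrinks the ground set by a factor of $2^{n^{O(1)}}$.

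The bookkeeping combines Mirsky's labeling by longest chains \cite{Mirsky} with the tree argument of Erd\H{o}s and Rado \cite{ER}. Binary trees of logarithmic depth were used to save an exponential in a different Ramsey problem by \c{C}i\c{c}eksiz, Jin, R\"aty, and Tomon \cite{CJRT}.

\subsection{Sufficient conditions}

\begin{lemma}\label{lemma:basic}
Let $|S|=n$, and let $g$ be a non-negative function on the pairs of $S$. Then $g\in\cC(S)$ if either
\begin{enumerate}
\item[(i)] $g(a,c)\leq g(b,c)$ for all $a<b<c$, or
\item[(ii)] $g(a,c)\leq n^{-2}\max\{g(a,b),g(b,c)\}$ for all $a<b<c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $a<c$ and $T=\{y:y<a\}\cup\{c\}$, the cut $\delta_T$ is the indicator of the pairs $(b,c)$ with $a\leq b<c$. Each $g(\cdot,c)$ is non-negative and increasing, so $g$ is a non-negative combination of these cuts.

(ii) By induction, if an increasing path from $a$ to $c$ has at least two steps, then $g(a,c)$ is at most $n^{-2}$ times the largest value of $g$ on a step. Let $e=(a,c)$ be a pair with $g(e)>0$. Let $T_e$ be the set of points that cannot be reached from $a$ by an increasing path all of whose steps $e'$ satisfy $e'\neq e$ and $g(e')<n^2g(e)$. Then $a\notin T_e$ and $c\in T_e$, so $\delta_{T_e}(e)=1$. Every other pair $e'$ with $\delta_{T_e}(e')=1$ has $g(e')\geq n^2g(e)$.

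Go through the pairs $e$ with $g(e)>0$ in increasing order of $g(e)$, and set
$$w_e=g(e)-\sum_{e'\neq e}w_{e'}\delta_{T_{e'}}(e).$$
Only pairs with $0<g(e')\leq n^{-2}g(e)$ contribute to the sum, so $w_e$ is well defined, and inductively $0\leq w_e\leq g(e)$. Hence $g=\sum_ew_e\delta_{T_e}\in\cC(S)$.
\end{proof}

\begin{definition}
A \emph{left chain} of length $\ell$ for $Z\subset V$ consists of points $x_1<\dots<x_\ell<Z$ and positive numbers $\lambda_1,\dots,\lambda_\ell$ such that for all $1\leq i<j\leq\ell$ and $y,y'\in\{x_{j+1},\dots,x_\ell\}\cup Z$,
\begin{enumerate}
\item[(C1)] $\tau(x_i,x_j,y)\geq\lambda_j$,
\item[(C2)] $\tau(x_{j-1},x_j,y)\leq\Lambda\lambda_{j-1}$,
\item[(C3)] $\tau(x_i,x_j,y)-\tau(x_i,x_j,y')$ is within $\lambda_j/n$ of an integer multiple of $\Omega\lambda_j$.
\end{enumerate}
A pair $(a,b)$ of $Z$ is \emph{close} to the chain if $\tau(x_\ell,a,b)\leq\Lambda\lambda_\ell$. Every pair is close to the empty chain. \emph{Right chains} are defined by reversing the order.
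\end{definition}

\begin{lemma}\label{lemma:chain}
The points of a chain of length $n$ form a decomposable set.
\end{lemma}

\begin{proof}
By symmetry, consider a left chain, and identify $x_i$ with $i$. Put $v(i,j)=\tau(i,j,j+1)$ for $1\leq i<j<n$. By (\ref{eq:cocycle}), a function of the form $\partial g$ is determined by its values on the triples $(i,j,j+1)$, so it is enough to represent these values.

Conditions (C1) and (C2) give $\lambda_{l+1}\leq\Lambda\lambda_l$ for $l\leq n-2$. Also, (\ref{eq:cocycle}) gives $v(l,j)\leq\tau(l,l+1,j+1)+v(l+1,j)$ for $l<j-1$. Therefore,
$$v(b,j)\leq\sum_{l=b}^{j-1}\tau(l,l+1,j+1)\leq\sum_{l=b}^{j-1}\Lambda\lambda_l\leq\frac{\Omega\lambda_b}{2}.$$
For $a<b<j$, we have $v(b,j)-v(a,j)=\tau(a,b,j)-\tau(a,b,j+1)$. This number is at most $\Omega\lambda_b/2$, so by (C3) it is at most $\lambda_b/n$. Hence
$$w(b,j):=v(b,j)-\min_{a\leq b}v(a,j)\in[0,\lambda_b/n].$$

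For $b<j<n$, let $U_{b,j}=\{b\}\cup\{j+1,\dots,n\}$ and $I_{b,j}=\{b+1,\dots,j\}$. Then $\partial\delta_{U_{b,j}}(i,l,l+1)=1$ if and only if $l=b$ or $(i,l)=(b,j)$, while $\partial\delta_{I_{b,j}}(i,l,l+1)=1$ if and only if $l=j$ and $i\leq b$. So the value of $\tau-\sum_{b,j}w(b,j)\partial\delta_{U_{b,j}}$ on $(i,l,l+1)$ is
$$\min_{a\leq i}v(a,l)-\sum_{l<j<n}w(l,j).$$
This is decreasing in $i$, and it is non-negative because $v(a,l)\geq\lambda_l$ by (C1). Thus the difference is a non-negative combination of the functions $\partial\delta_{I_{b,l}}$.
\end{proof}

\subsection{Gluing}

To glue repeatedly, we need membership in $\cC(S)$ with some room to spare.

\begin{definition}
Let $g$ be a gauge and $0\leq k\leq D$. A set $S$ of size $2^k$ is \emph{$k$-good for $g$} if $g+\Delta\psi\in\cC(S)$ for every $\psi:S\to\mathbb R$ with $|\psi|\leq\varepsilon_k\min_Sg$, where the minimum is over the pairs of $S$. Every singleton is $0$-good.
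\end{definition}

Let $f,g$ be gauges and $\sigma>0$. The \emph{type with respect to $g$} of a pair $e$ with $f(e)\geq2\Gamma\sigma$ is
$$\begin{cases}
1&\text{if }2f(e)\leq g(e),\\
2&\text{if }f(e)\leq g(e)<2f(e),\\
3&\text{if }\Gamma\sigma\leq g(e)<f(e),\\
4&\text{if }g(e)<\Gamma\sigma.
\end{cases}$$
Write $g_1=g_2=f$ and $g_3=g_4=g$, so that $g_t=\min\{f,g\}$ on the pairs of type $t$.

\begin{lemma}\label{lemma:glue}
Let $1\leq k\leq D$, let $A<B$, and let $f,g$ be gauges on $A\cup B$ with $f\leq\sigma$ and $g\geq\Gamma\sigma$ on $A\times B$. Let $t,t'\in\{1,2,3,4\}$, not both equal to $4$. Suppose that $f\geq2\Gamma\sigma$ inside $A$ and inside $B$, that all pairs of $A$ have type $t$, and that all pairs of $B$ have type $t'$. If $A$ is $(k-1)$-good for $g_t$ and $B$ is $(k-1)$-good for $g_{t'}$, then $A\cup B$ is $k$-good for $g$.
\end{lemma}

\begin{proof}
Reversing the order if necessary, assume that $t\neq4$. Let $S=A\cup B$, $s=|A|=|B|\leq n/2$, $\gamma=\min_Sg$ and $\mu=\max\{\gamma,\Gamma\sigma\}$. Write $g=f+\Delta\varphi$. On $A\times B$ we have $\Delta\varphi\geq g/2\geq\mu/2$, so after adding a constant, $\varphi\leq-\mu/4$ on $A$ and $\varphi\geq\mu/4$ on $B$. Fix $\psi$ with $|\psi|\leq\varepsilon_k\gamma$. We have to show that $g+\Delta\psi\in\cC(S)$.

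We write a function on the pairs of $S$ as $[F_A,F_{AB},F_B]$, listing its restrictions to $A$, to $A\times B$ and to $B$. The variables $a$ and $b$ range over $A$ and $B$. We need three observations.
\begin{enumerate}
\item[(a)] If $F\in\cC(B)$, then $[0,0,F]\in\cC(S)$. To see this, replace each $T\subset B$ by $T\cup A$.
\item[(b)] Let $u:A\to\{0,1\}$ and $v:B\to\{0,1\}$ be monotone, and let $T=u^{-1}(0)\cup v^{-1}(1)$. Then $\delta_T=[F_A,u(a)v(b),F_B]$. Here $F_A=0$ if $u$ is increasing and $F_A=-\Delta u$ if $u$ is decreasing, while $F_B=\Delta v$ if $v$ is increasing and $F_B=0$ if $v$ is decreasing. Every non-negative monotone function is a non-negative combination of $\{0,1\}$-valued functions that are monotone in the same direction.
\item[(c)] If $\omega$ is a function on $\{1,\dots,s\}$ with $|\omega|\leq\theta$, then $\omega+2s\theta$ is the sum of an increasing and a decreasing function, both with values in $[0,2s\theta]$. Take $\omega(j)+(2j-1)\theta$ and $(2s-2j+1)\theta$.
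\end{enumerate}

First we account for the values of $f$ on $A\times B$. Let $B=\{b_1<\dots<b_s\}$, and write $f(a,b)=\sum_{i=1}^sc_i(a)\mathbf 1_{b\leq b_i}$, where $|c_i|\leq\sigma$. Split each $c_i+2s\sigma$ as in (c), and apply (b) to the two parts with $v=\mathbf 1_{b\leq b_i}$. Summing over $i$, we get
$$[-\Delta\zeta_0,\ f(a,b)+\xi_0(b),\ 0]\in\cC(S)$$
for some functions $\zeta_0$ on $A$ and $\xi_0$ on $B$ with values in $[0,2s^2\sigma]$. Subtracting this from $g+\Delta\psi$ leaves
\begin{equation}\label{eq:two}
[g+\Delta(\psi+\zeta_0),\ -(\varphi+\psi)(a),\ 0]+[0,\ (\varphi+\psi-\xi_0)(b),\ g+\Delta\psi].
\end{equation}
It now suffices to prove the following statement.
\begin{enumerate}
\item[($*$)] Let $\xi,\zeta$ be functions on $B$ with $|\xi|,|\zeta|\leq n^2\sigma$, where $\zeta=0$ if $t'=4$. Then
$$[0,\ (\varphi+\psi+\xi)(b),\ g+\Delta(\psi+\zeta)]\in\cC(S).$$
\end{enumerate}
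Indeed, ($*$) covers the second term of (\ref{eq:two}). As $t\neq4$, it also covers the first term after we reverse the order and use $-\varphi,-\psi,0,-\zeta_0$ in place of $\varphi,\psi,\xi,\zeta$.

To prove ($*$), let $\beta=\varphi+\psi+\xi$ and $\theta=2\varepsilon_k\mu$. Since $n^2\sigma=\varepsilon_D\Gamma\sigma$, both $|\psi+\xi|$ and $|\psi+\zeta|$ are at most $\theta$. Moreover $n\theta\leq\mu/4$, so $\beta\geq0$. By (a) and (b), it is enough to write $\beta=\beta^++\beta^-$ with $\beta^+\geq0$ increasing and $\beta^-\geq0$ decreasing, in such a way that
$$F:=g+\Delta(\psi+\zeta-\beta^+)\in\cC(B).$$
In each case below, $F\in\cC(B)$ follows because $B$ is $(k-1)$-good for $g_{t'}$.

\begin{description}
\item[Case $t'=1$.] On the pairs of $B$, we have $\Delta\varphi\geq g/2\geq\mu/2\geq2\theta$, so $\beta$ is increasing. Take $\beta^+=\beta$. Then $F=f+\Delta(\zeta-\xi)$, and $|\zeta-\xi|\leq2n^2\sigma\leq\varepsilon_{k-1}\min_Bf$.

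\item[Case $t'\in\{2,3\}$.] Here $g_{t'}\geq\mu/2$ on the pairs of $B$. By (c), write $\psi+\xi+2s\theta=u+v$ with $u$ increasing and $v$ decreasing. The function $\varphi-2s\theta$ is non-negative. It is increasing if $t'=2$, and then we take $\beta^+=u+\varphi-2s\theta$. It is decreasing if $t'=3$, and then we take $\beta^+=u$. In both cases $F=g_{t'}+\Delta(\psi+\zeta-u)$, and $|\psi+\zeta-u|\leq2n\theta=\varepsilon_{k-1}\mu/2$.

\item[Case $t'=4$.] On the pairs of $B$, we have $-\Delta\varphi=f-g\geq\Gamma\sigma>g\geq\gamma$, so $-\Delta\varphi\geq\mu$ and $\beta$ is decreasing. Take $\beta^+=0$. Then $F=g+\Delta\psi$, and $|\psi|\leq\varepsilon_{k-1}\min_Bg$.\qedhere
\end{description}
\end{proof}

\subsection{Proof of Theorem \ref{thm:ordered}}

Assume for a contradiction that $|V|\geq2^{n^{39}}$ and that no subset of size $n$ is decomposable. By Lemma \ref{lemma:chain}, all chains have length less than $n$. Set $P=n^9$ and $K=n^{30}$.

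Lemma \ref{lemma:glue} does not apply when $g$ is small on $A\times B$, or when both sides have type $4$. In the next definition, the set $W$ deals with the first situation and the reserve gauge $g'$ with the second.

\begin{definition}
A \emph{task} on $Z$ is a tuple $Q=(G,g,k,g',k',W)$. Here $G$ is a graph on $Z$, viewed as a set of pairs, $W<Z$, $g$ is a gauge on $W\cup Z$, $g'$ is a gauge on $Z$, and $k,k'\in\{0,\dots,D\}$. We require that
\begin{enumerate}
\item[(T1)] $g'(e')\geq4\Gamma g(e)$ for all $e,e'\in G$,
\item[(T2)] $g(w,c)\leq g(b,c)$ for all $w<b<c$ in $W\cup Z$ such that $w\in W$, and $b\in W$ or $(b,c)\in G$.
\end{enumerate}
A \emph{solution} of $Q$ is a clique of $G$ that is $k$-good for $g$ or $k'$-good for $g'$. The \emph{weight} of $Q$ is $n7^{k+k'}-|W|$.
\end{definition}

By (T2) and Lemma \ref{lemma:basic}(i), we always have $|W|<n$, so weights are positive.

\begin{definition}
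A \emph{state} on $Z$ consists of a collection of left and right chains for $Z$, and a family $\cF_{\ell,r}$ of tasks on $Z$ for each $0\leq\ell,r<n$. The collection contains the two empty chains and is closed under taking initial subchains. For a pair $e$ of $Z$, let $\ell(e)$ and $r(e)$ be the largest lengths of a left and of a right chain in the collection to which $e$ is close. The \emph{weight} $p$ of the state is the sum of the weights of the tasks in all the families. We require that
\begin{enumerate}
\item[(S1)] $p<P$, and there are at most $P-p$ non-empty chains,
\item[(S2)] for all $\ell,r$, every pair $e$ with $\ell(e)\leq\ell$ and $r(e)\leq r$ lies in the graph of some task in $\cF_{\ell,r}$.
\end{enumerate}
\end{definition}

Chains, tasks and states on $Z$ can be restricted to any subset of $Z$.

\begin{claim}\label{claim:main}
If a state on $Z$ has weight $p$ and $|Z|\geq2^{(p+1)K}$, then one of its tasks has a solution.
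\end{claim}

The claim implies the theorem. Indeed, let $h'=h+\Delta\varphi$, where $\varphi$ increases so fast that $h'\geq4\Gamma\max h$. Take only the empty chains, and let each $\cF_{\ell,r}$ consist of the task $(G,h,D,h',D,\emptyset)$, with $G$ the complete graph on $V$. This is a state of weight $n^349^D<P$, and $|V|\geq2^{PK}$. A solution is a decomposable set of size $n$, which is a contradiction.

\begin{proof}[Proof of Claim \ref{claim:main}]
We use induction on $p$. The case $p=0$ cannot occur, by (S2). Assume that $|Z|=2^{(p+1)K}$ and that no task has a solution. In particular, $k,k'\geq1$ in every task. Call a subset of $Z$ \emph{large} if it has at least $2^{-K/2}|Z|$ elements.

\medskip
\noindent\textbf{Step 1: a pivot and a scale.} Color each pair $e$ of $Z$ by $(Q,\kappa)$ as follows. The task $Q$ is a member of $\cF_{\ell(e),r(e)}$ whose graph contains $e$; tasks of different families count as different. The gauge $\kappa$ is one with the smallest value at $e$ among the following candidates: the gauge $g$ of $Q$, the gauges $\tau(z,\cdot,\cdot)$ for points $z$ of left chains, and the gauges $\tau(\cdot,\cdot,z)$ for points $z$ of right chains. There are at most $q=P(P+1)$ colors. Let $m_0=q^{qn}$, so that $\log m_0=O(n^{19}\log n)$.

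Call a triple $a<b<c$ \emph{special} if its pairs have the same color $(Q,\kappa)$ and
$$\kappa(a,c)>n^{-2}m,\qquad\text{where } m=\max\{\kappa(a,b),\kappa(b,c)\}.$$
Any $m_0$ points contain a monochromatic set of size $n$. That set is not decomposable, so it contains a special triple by Lemma \ref{lemma:basic}(ii). By double counting, there are at least $|Z|^3/m_0^3$ special triples.

A special triple has \emph{left pivot} $a$ if $m=\kappa(a,b)$, and \emph{right pivot} $c$ otherwise. Its other two points form its \emph{base}. As $\kappa(a,c)\leq2m$, we have $m>0$. The \emph{scale} of the triple is the number $\lambda\in\{2^i:i\in\mathbb Z\}$ with $\lambda\leq n^{-2}m<2\lambda$. On both pairs containing the pivot, $\kappa$ lies in $[\lambda,4n^2\lambda)$. Furthermore,
\begin{equation}\label{eq:scale}
\tau(a,b,c)\leq2m<4n^2\lambda\leq4m.
\end{equation}

At least $|Z|^2/(2qm_0^3)$ special triples have the same color $(Q,\kappa)$ and the same pivot $x$ on the same side. Let $H_\lambda$ be the set of bases of those with scale $\lambda$. A point $y$ is covered by $H_\lambda$ for at most $2D+2$ values of $\lambda$, since the value of $\kappa$ on $\{x,y\}$ must lie in $[\lambda,4n^2\lambda)$. Hence $\sum_\lambda|H_\lambda|^{1/2}\leq(2D+2)|Z|$, and for some $\lambda$,
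$$|H_\lambda|^{1/2}\geq\frac{|Z|}{2qm_0^3(2D+2)}.$$
Fix this $\lambda$, and put $\sigma=4n^2\lambda$ and $\alpha=m_0^{-7}$. Then $|H_\lambda|\geq2\alpha|Z|^2$.

Let $Q=(G,g,k,g',k',W)\in\cF_{\ell,r}$. We treat a left pivot, and put $f=\tau(x,\cdot,\cdot)$. For a right pivot, the only changes are that $f=\tau(\cdot,\cdot,x)$ and that Step 2 extends a right chain. We have $H_\lambda\subset G$, and $f\leq\sigma$ on $H_\lambda$ by (\ref{eq:scale}). By (\ref{eq:scale}) and the choice of $\kappa$, some $e\in G$ satisfies $\sigma\leq4\kappa(e)\leq4g(e)$. So (T1) gives
\begin{equation}\label{eq:reserve}
g'\geq\Gamma\sigma\quad\text{on }G.
\end{equation}
Choose $H\subset H_\lambda$ with $|H|\geq\alpha|Z|^2$ such that either $g<\Gamma\sigma$ on all of $H$, or $g\geq\Gamma\sigma$ on all of $H$. For non-empty $A\subset Z$, let $N(A)$ be the set of $b$ such that $(a,b)\in H$ for every $a\in A$. Thus $A<N(A)$.

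\medskip
\noindent\textbf{Step 2: using the induction hypothesis.} Let $Y$ be any large set of points covered by $H$. For $y\in Y$, the pair $(x,y)$ has color $(Q,\kappa)$, so it is close to a left chain of length $\ell$. Pass to a subset of $Y$ on which this chain is always the same, say with points $x_1,\dots,x_\ell$. Then pass to a further subset $Y'$ on which, for each $i\leq\ell$, the residues of $\tau(x_i,x,y)$ modulo $\Omega\lambda$ lie in a single interval of length $\lambda/n$. We can do so with
$$|Y'|\geq\frac{|Y|}{(P+1)(n\Omega)^n}\geq2^{-K}|Z|=2^{pK}.$$
Appending $x$ with the number $\lambda$ gives a left chain of length $\ell+1$ for $Y'$. Indeed, (C1) holds as $\tau(x_i,x,y)\geq\kappa(x,y)\geq\lambda$, (C2) holds by closeness, and (C3) holds by the choice of $Y'$.

Restrict the state to $Y'$ and add this chain. No value $\ell(e)$ or $r(e)$ decreases, and the pairs close to the new chain now have $\ell(e)>\ell$. So the only edges of $G$ that are still needed for (S2) are those of
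$$G^*=\{e\in G:\ e\subset Y',\ f(e)>\Lambda\lambda\}.$$
Note that $\Lambda\lambda=4\Gamma^2\sigma$. If we replace $Q$ by tasks of smaller total weight whose graphs cover $G^*$, we obtain a state to which the induction hypothesis applies. The other tasks have no solutions, so we have shown the following.
\begin{enumerate}
\item[($**$)] If some tasks on $Y'$ have total weight less than that of $Q$, and their graphs cover $G^*$, then one of them has a solution.
\end{enumerate}

\noindent\textbf{Step 3: the case $g<\Gamma\sigma$ on $H$.} Choose $w$ with $|N(\{w\})|\geq\alpha|Z|$, and apply Step 2 to the large set $Y=N(\{w\})$. For $(b,c)\in G^*$, the equality $\partial g(w,b,c)=\partial f(w,b,c)$ gives
$$g(b,c)-g(w,c)\geq f(b,c)-f(w,c)-g(w,b)\geq4\Gamma^2\sigma-\sigma-\Gamma\sigma\geq0.$$
Also, $(w,c)\in G$ for every $c\in Y'$. Together with (T2) for $Q$, this shows that $(G^*,g,k,g',k',W\cup\{w\})$ is a task on $Y'$. It has smaller weight than $Q$, so it has a solution by ($**$). This is also a solution of $Q$, a contradiction.

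\medskip
\noindent\textbf{Step 4: the case $g\geq\Gamma\sigma$ on $H$.} We use dependent random choice (see \cite{FS}). Pick $j=2nP$ points of $Z$ independently and uniformly, and let $X_0$ be the set of $a$ such that $N(\{a\})$ contains all of them. By convexity, $\mathbb E|X_0|\geq\alpha^j|Z|\geq2^{-K/4}|Z|$, as $j\log(1/\alpha)=O(n^{29}\log n)$. The expected number of $n$-sets $A\subset X_0$ for which $N(A)$ is not large is at most $|Z|^n2^{-jK/2}\leq1$. Deleting a point from each such set, we find a large set $X$ such that $N(A)$ is large for every non-empty $A\subset X$ with $|A|\leq n$.

Given $Y$ and $G^*$ as in Step 2, define types using $f$ and $\sigma$. Let $G_t$ be the set of edges of $G^*$ of type $t$ with respect to $g$. Let $G_t'$ be the set of edges of $G_4$ of type $t$ with respect to $g'$. By (\ref{eq:reserve}), $G_4'$ is empty. Put
$$Q_t=(G_t,g_t,k-1,g',k',\emptyset)\quad(t\leq4),\qquad Q_t'=(G_t',g,k,g_t',k'-1,\emptyset)\quad(t\leq3).$$
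These are tasks. For $Q_t$, condition (T1) holds as $g_t\leq g$ on $G_t$. For $Q_3'$ it is inherited from $Q$. For $Q_1'$ and $Q_2'$ it holds as $f>4\Gamma^2\sigma$ and $g<\Gamma\sigma$ on $G_4$.

Each of these tasks has weight $n7^{k+k'-1}$, so any six of them weigh less than $Q$. Thus ($**$) applies both to $\{Q_1,Q_2,Q_3,Q_4\}$ and to $\{Q_1,Q_2,Q_3,Q_1',Q_2',Q_3'\}$. Call a set a \emph{half of type $t$} if it is a clique of $G_t$ that is $(k-1)$-good for $g_t$. Call it a \emph{reserve half} if, for some $t\leq3$, it is a clique of $G_t'$ that is $(k'-1)$-good for $g_t'$. As $Q$ has no solution, a solution of $Q_t$ must be a half of type $t$, and a solution of $Q_t'$ must be a reserve half. Hence every large set of points covered by $H$ contains
\begin{enumerate}
\item[(I)] a half of type at most $3$, or
\item[(II)] both a half of type $4$ and a reserve half.
\end{enumerate}

Apply this to $X$, and let $A^*$ be the union of the one or two sets obtained. As $|A^*|\leq n$, we can apply it to $N(A^*)$ as well. If (I) occurs at least once, we have halves $A\subset A^*$ and $B\subset N(A^*)$, not both of type $4$. Since $A\times B\subset H$, Lemma \ref{lemma:glue} shows that $A\cup B$ is $k$-good for $g$. If (II) occurs both times, we have reserve halves $A\subset A^*$ and $B\subset N(A^*)$. Then Lemma \ref{lemma:glue} and (\ref{eq:reserve}) show that $A\cup B$ is $k'$-good for $g'$. In either case $A\cup B$ is a clique of $G$, so it is a solution of $Q$. This contradiction proves the claim, and with it Theorem \ref{thm:ordered}.
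\end{proof}

\section{Metric spaces}\label{sect:metric}

In this section, we prove Theorem \ref{thm:main}. Call a metric space \emph{embeddable} if it embeds isometrically into $\ell_1$. For arbitrary points $a,b,c$, write $\tau(a,b,c)=d(a,b)+d(b,c)-d(a,c)$.

\begin{definition}
An ordered subset of a metric space is \emph{straight} if for all $a<b<c$ in it,
$$\tau(a,b,c)\leq\frac1n\min\{d(a,b),d(b,c)\}.$$
\end{definition}

We will apply Theorem \ref{thm:ordered} to a straight set, which is provided by the next lemma.

\begin{lemma}\label{lemma:straight}
Let $M\geq2^{n^4}$. Every metric space with at least $M^{7n^2}$ points contains an embeddable set of size $n$ or a straight set of size $M$.
\end{lemma}

As in \cite{BFM}, we first dispose of sets whose distances are all comparable, and then look for nested clusters. We also pass to geometric sequences, in which a single term dominates each expression. This device was used for semi-algebraic and semi-linear relations by Bukh and Matou\v sek \cite{BM} and by Jin and Tomon \cite{JT}.

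\subsection{Some embeddable spaces}

\begin{lemma}\label{lemma:star}
Let $|S|=n$, and suppose that there is $r:S\to[0,\infty)$ such that for all distinct $a,b\in S$,
$$0\leq r(a)+r(b)-d(a,b)\leq\frac2n\min\{r(a),r(b)\}.$$
Then $S$ is embeddable. Consequently, if the largest distance among $2^{n^3}$ points is at most $n^3$ times the smallest, then $n$ of these points form an embeddable set.
\end{lemma}

\begin{proof}
Let $\theta_{ab}=(r(a)+r(b)-d(a,b))/2$. For each pair $\{a,b\}$, use a coordinate equal to $\theta_{ab}$ at $a$ and $b$, and to $0$ elsewhere. For each $a$, use a coordinate equal to $r(a)-\sum_{b\neq a}\theta_{ab}\geq0$ at $a$, and to $0$ elsewhere. The images of $a$ and $b$ are at distance $r(a)+r(b)-2\theta_{ab}=d(a,b)$.

For the second statement, cover the distances by $O(n\log n)$ intervals of the form $[(1-1/n)t,t]$. By Ramsey's theorem, some $n$ points have all their distances in one such interval. Take $r=t/2$.
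\end{proof}

\begin{lemma}\label{lemma:peel}
Let $x_1,\dots,x_m$ be distinct points. Suppose that $\tau(a,b,c)\geq2m\,d(x_j,x_{j+1})$ whenever $j<m$, $a,b,c\in\{x_1,\dots,x_j\}$ and $b\notin\{a,c\}$. Then $\{x_1,\dots,x_m\}$ is embeddable.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m\leq2$ being clear. Let $r=d(x_{m-1},x_m)$ and $v(y)=\tau(y,x_{m-1},x_m)/2$. Then $0\leq v\leq r$, $v(x_{m-1})=0$ and $v(x_m)=r$. Put $d'(y,z)=d(y,z)-|v(y)-v(z)|$. By the definition of $v$, we have $d'(y,x_m)=d'(y,x_{m-1})$ for every $y$.

For $a,b,c\in\{x_1,\dots,x_{m-1}\}$ with $b\notin\{a,c\}$, passing from $d$ to $d'$ lowers $\tau(a,b,c)$ by at most $2r\leq\tau(a,b,c)/m$. As $a=c$ is allowed and $d'\leq d$, it follows that $d'$ is a metric on these points that satisfies the hypothesis for $m-1$. Embed it, send $x_m$ to the image of $x_{m-1}$, and add $v$ as a new coordinate.
\end{proof}

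\begin{lemma}\label{lemma:geometric}
Let $M\geq2^{n^4}$. If the distances from some point $o$ meet at least $M^{4n}$ of the intervals $[2^i,2^{i+1})$, $i\in\mathbb Z$, then there is an embeddable set of size $n$ or a straight set of size $M$.
\end{lemma}

\begin{proof}
Using every $(2D+6)$-th of the intervals that are met, choose $M^{3n}\geq(2n+M)^{2n}$ points $y_i$ such that the distances $r_i=d(o,y_i)>0$ satisfy $r_{i+1}\leq r_i/(32n^2)$. Color the pair $i<j$ red if $\tau(y_i,o,y_j)\leq r_j/(4n)$, blue if $\tau(y_i,y_j,o)\leq r_j/(4n)$, and green otherwise. Note that replacing $o$ by $y_k$ changes a value of $\tau$ by at most $2r_k$.

A red clique of size $n$ is embeddable by Lemma \ref{lemma:star}. For $i<j<k$ in a blue clique, we have $\tau(y_i,y_j,y_k)\leq r_j/(4n)+2r_k\leq r_j/(2n)$, while $d(y_i,y_j)$ and $d(y_j,y_k)$ are at least $r_j/2$. So a blue clique is straight.

Finally, let $i<j<k$ lie in a green clique. All three values of $\tau$ on the triangle $y_i,y_j,o$ are at least $r_j/(4n)$, so those on the triangle $y_i,y_j,y_k$ are at least $(8n-2)r_k\geq4nr_k$. Also, $2d(y_i,y_k)\geq4nr_k$ for all $i<k$. Two points with indices at least $k$ are at distance at most $2r_k$. Hence a green clique of size $n$ is embeddable by Lemma \ref{lemma:peel}.
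\end{proof}

\subsection{Finding a straight set}

\begin{proof}[Proof of Lemma \ref{lemma:straight}]
Suppose that the space contains neither kind of set. We first show that large subsets contain many well separated clusters.

Let $Z$ be a subset with $|Z|\geq M^{7n}$, and let $u=\lceil|Z|/M^{6n}\rceil$. For $y\in Z$, let $\rho(y)>0$ be the least radius such that the closed ball around $y$ contains at least $u$ points of $Z$. We claim that there is $C\subset Z$ with $|C|\geq M^n$ and
\begin{equation}\label{eq:separated}
d(x,y)\geq12n^2\max\{\rho(x),\rho(y)\}\quad\text{for all distinct }x,y\in C.
\end{equation}
Go through $Z$ in increasing order of $\rho$. If some $x$ already in $C$ has $d(x,y)<12n^2\rho(y)$, assign $y$ to one such $x$. Otherwise, add $y$ to $C$. Then (\ref{eq:separated}) holds.

Fix $x\in C$ and $t>0$, and let $E$ be the set of points $y$ assigned to $x$ with $d(x,y)\in[t,2t)$. Each of them has $\rho(y)>t/(12n^2)$. A maximal subset of $E$ with all distances greater than $t/(12n^2)$ has fewer than $2^{n^3}$ points, by Lemma \ref{lemma:star}. The closed balls of radius $t/(12n^2)$ around its points cover $E$, and each contains fewer than $u$ points of $Z$. So $|E|\leq2^{n^3}u$. By Lemma \ref{lemma:geometric}, at most $M^{4n}2^{n^3}u$ points are assigned to $x$ in total, and this gives $|C|\geq M^n$.

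\medskip
Next, we construct points $x_1,\dots,x_n$ and sets $Z_0\supset Z_1\supset\dots\supset Z_n$, where $Z_0$ is the whole space, $x_{j+1}\in Z_j\setminus Z_{j+1}$ and $|Z_{j+1}|\geq|Z_j|/M^{6n}$. We maintain that for every $y\in Z_j$,
\begin{equation}\label{eq:invariant}
\tau(a,b,c)\geq2n\diam Z_j\quad\text{whenever }a,b,c\in\{x_1,\dots,x_j,y\}\text{ and }b\notin\{a,c\}.
\end{equation}
For $j=0$, there is nothing to check. Given $Z_j$ with $j<n$, we have $|Z_j|\geq M^{7n}$, so we may define $\rho$ and $C$ as above for $Z=Z_j$. Let
$$\nu(x,y)=\max_{i\leq j}|d(x_i,x)-d(x_i,y)|\qquad\text{and}\qquad\eta(x,y)=d(x,y)-\nu(x,y)\geq0,$$
where $\nu=0$ if $j=0$.

Suppose first that $\eta(x,y)<6n\rho(y)$ for all distinct $x,y\in C$. Then $\nu(x,y)>0$ by (\ref{eq:separated}). For $i\leq j$ and distinct $x,y\in C$, write $x\prec_iy$ if $d(x_i,y)-d(x_i,x)=\nu(x,y)$. Since $\nu$ satisfies the triangle inequality, each $\prec_i$ is a strict partial order, and any two points of $C$ are comparable in one of them. So a point of $C$ is determined by its heights in these $j$ orders. As $|C|\geq M^n$, some $\prec_i$ linearly orders $M$ of the points. For $a\prec_ib\prec_ic$, we have $\nu(a,c)=\nu(a,b)+\nu(b,c)$, and therefore
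$$\tau(a,b,c)\leq\eta(a,b)+\eta(b,c)\leq12n\rho(b)\leq\frac1n\min\{d(a,b),d(b,c)\}.$$
These $M$ points form a straight set, contrary to our assumption.

Hence there are distinct $x,y\in C$ with $\eta(x,y)\geq6n\rho(y)$. Let $x_{j+1}=x$, and let $Z_{j+1}$ consist of the points of $Z_j$ within distance $\rho(y)$ of $y$. Then $x\notin Z_{j+1}$, $|Z_{j+1}|\geq u$ and $\diam Z_{j+1}\leq2\rho(y)$. It remains to check (\ref{eq:invariant}) for triples containing both $x$ and a point $y'\in Z_{j+1}$. The numbers $\tau(x_i,x,y')$, $\tau(x_i,y',x)$ and $2d(x,y')$ are all at least
$$\eta(x,y')\geq(6n-2)\rho(y)\geq2n\diam Z_{j+1}.$$
Moreover, (\ref{eq:invariant}) for $Z_j$ and (\ref{eq:separated}) give
$$\tau(x,x_i,y')\geq2d(x_i,x)-2d(x,y')\geq(2n-2)\diam Z_j\geq2n\diam Z_{j+1}.$$
This completes the construction.

For $1\leq j<n$, both $x_j$ and $x_{j+1}$ lie in $Z_{j-1}$. So (\ref{eq:invariant}) shows that $x_1,\dots,x_n$ satisfy the hypothesis of Lemma \ref{lemma:peel}. They form an embeddable set, a contradiction.
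\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be the largest power of two with $7n^{41}\leq\log N$. For large $N$, we have $n\geq(\log N)^{1/42}$. Apply Lemma \ref{lemma:straight} with $M=2^{n^{39}}$ to a metric space on $N$ points. We may assume that it gives a straight set of size $M$. The metric $d$ is subadditive on this ordered set, so by Theorem \ref{thm:ordered} there is a straight decomposable set $S=\{x_1<\dots<x_n\}$. We show that $S$ is embeddable.

Write $\partial d=\sum_Tw_T\partial\delta_T$ on $S$, with $w_T\geq0$. We may omit the initial and final segments $T$ of $S$, since $\partial\delta_T=0$ for these. Let $d'=\frac12\sum_Tw_Td_T$. As $\partial d_T=2\partial\delta_T$, we have $\partial d'=\partial d$, and so $d=d'+\Delta\varphi$ for some $\varphi$.

Suppose that one of the remaining sets $T$ separates $x_j$ from $x_{j+1}$. Then it also separates $x_j$ from an earlier point, or $x_{j+1}$ from a later point. Thus $\partial\delta_T=1$ on a triple containing $x_j$ and $x_{j+1}$. Since $S$ is straight,
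$$d'(x_j,x_{j+1})\leq\sum_{i<j}\tau(x_i,x_j,x_{j+1})+\sum_{i>j+1}\tau(x_j,x_{j+1},x_i)\leq d(x_j,x_{j+1}).$$
Hence $\varphi$ is increasing, and $d(a,b)=d'(a,b)+|\varphi(a)-\varphi(b)|$ for all $a,b\in S$. The coordinates $\varphi$ and $\frac12w_T\mathbf 1_T$ therefore embed $S$ isometrically into $\ell_1$.
\end{proof}

\section{Concluding remarks}\label{sect:remarks}

\begin{itemize}
\item Theorem \ref{thm:main} determines $R_1(N)$ only up to the power of $\log N$. We have not tried to optimize the exponent $1/42$, and finding the correct one appears to need further ideas.

\begin{problem}
Determine $\lim_{N\to\infty}\frac{\log R_1(N)}{\log\log N}$, if it exists.
\end{problem}

\item Being of negative type is a weaker requirement than embedding into $\ell_1$, and it can be tested by eigenvalues. It would be interesting to know whether every $N$-point metric space has a subspace of negative type that is larger than $R_1(N)$ by a factor of $(\log N)^{\Omega(1)}$.

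\item Our subspaces are built from chains and from binary trees, and they need not resemble one another in any stronger sense. One can ask for a short list of explicit families of $\ell_1$-metrics such that every metric space on $2^{n^{O(1)}}$ points contains an $n$-point member of one of them.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BLMN1} Y. Bartal, N. Linial, M. Mendel, and A. Naor. On metric Ramsey-type phenomena. \emph{Ann. of Math.} 162 (2005), 643--709.

\bibitem{BLMN2} Y. Bartal, N. Linial, M. Mendel, and A. Naor. Some low distortion metric Ramsey problems. \emph{Discrete Comput. Geom.} 33 (2005), 27--41. arXiv:math/0406358.

\bibitem{BFM} J. Bourgain, T. Figiel, and V. Milman. On Hilbertian subsets of finite metric spaces. \emph{Israel J. Math.} 55 (1986), 147--152.

\bibitem{BM} B. Bukh and J. Matou\v sek. Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1. \emph{Duke Math. J.} 163 (2014), 2243--2270.

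\bibitem{CJRT} R. A. \c{C}i\c{c}eksiz, Z. Jin, E. R\"aty, and I. Tomon. Exponential Erd\H{o}s--Szekeres theorem for matrices. arXiv:2305.07003.

\bibitem{DL} M. Deza and M. Laurent. \emph{Geometry of Cuts and Metrics}. Springer, 1997.

\bibitem{ER} P. Erd\H{o}s and R. Rado. Combinatorial theorems on classifications of subsets of a given set. \emph{Proc. London Math. Soc.} (3) 2 (1952), 417--439.

\bibitem{FS} J. Fox and B. Sudakov. Dependent random choice. \emph{Random Structures Algorithms} 38 (2011), 68--99.

\bibitem{GRS} R. L. Graham, B. L. Rothschild, and J. H. Spencer. \emph{Ramsey Theory}, 2nd edition. Wiley, 1990.

\bibitem{JT} Z. Jin and I. Tomon. Ramsey numbers of semi-algebraic and semi-linear hypergraphs. arXiv preprint, 2022.

\bibitem{MN} M. Mendel and A. Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.} 9 (2007), 253--275.

\bibitem{Mirsky} L. Mirsky. A dual of Dilworth's decomposition theorem. \emph{Amer. Math. Monthly} 78 (1971), 876--877.

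\bibitem{PSZ} F. Petrov, D. Stolyarov, and P. Zatitskiy. On embeddings of finite metric spaces in $\ell_\infty^n$. arXiv:0903.4355.

\end{thebibliography}

\end{document}
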